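# The arithmetic inner product formula with arbitrary ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/F$ be any CM extension with $F\neq\mathbb Q$. We prove Liu's arithmetic inner product formula on $\mathrm U(r,r)$, for every $r$, for tempered cuspidal representations that are generic at the finite places. The ramification of $E/F$ and of the $L$-parameter is unrestricted. Consequently, analytic rank one implies the nonvanishing of Chow groups predicted by Beilinson and Bloch, for every conjugate self-dual cuspidal representation of $\mathrm{GL}_{2r}(\mathbb A_E)$ of minimal regular weight. At the bad places we replace regular integral models by the Hodge–Tate period map.

## 1. Introduction

Let $E/F$ be a CM extension with $F\ne\mathbb Q$. Put $n=2r$, $G=\mathrm U(r,r)$ and $\mathbb A=\mathbb A_F$. Let $\pi$ be a cuspidal automorphic representation of $G(\mathbb A)$ such that:

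- **(a)** for $v\mid\infty$, $\pi_v$ is the holomorphic discrete series of Harish-Chandra parameter $\{\frac{n-1}2,\dots,\frac{1-n}2\}$;
- **(b)** for $v$ finite, $\pi_v$ is tempered;
- **(c)** the root number of $\pi$ is $-1$.

Theta dichotomy attaches to $\pi$ an incoherent, totally positive definite hermitian space $V$ of rank $n$ over $\mathbb A_E$. The group $H=\mathrm U(V)$ has smooth projective Shimura varieties $X_L/E$ of dimension $2r-1$. For a lowest weight form $\varphi\in\pi$ and $\phi\in\mathscr S(V_f^r)$, Kudla's generating series of special cycles gives the arithmetic theta lift
$$\Theta(\varphi,\phi)=\int_{G(F)\backslash G(\mathbb A)}\overline{\varphi(g)}\,Z(g,\phi)\,dg\ \in\ \mathrm{CH}^r(X_L)_{\mathbb C}.$$
Liu [Liu1] conjectured a formula for its height. It is a higher-dimensional Gross–Zagier formula.

**Previous results.** For $r=1$ the formula is known with arbitrary ramification [Liu2]; see [Liu3] for higher weights. For $r\ge2$ the known cases are due to Li–Liu [LL1, LL2] and Chi [Chi]. The modularity hypothesis of Li–Liu was proved by Raum [Rau].

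These results for $r\geq 2$ require every $2$-adic place to split in $E$. They also require $\pi_v$ to be spherical or "almost spherical" at every nonsplit finite place, with further conditions on ramification over $\mathbb Q$. Each local type has needed its own regular model and its own Kudla–Rapoport formula.

**Theorem A.** *Assume (a)–(c), and that each finite component $\pi_v$ is generic for some Whittaker datum. Let $\varphi_1,\varphi_2\in\pi$ be factorizable lowest weight forms, and let $\phi_1,\phi_2\in\mathscr S(V_f^r)^L$ be factorizable, with $L$ neat. Let $\ell$ be an odd prime, unramified in $E$, at which these data are unramified. Then the classes $\Theta(\varphi_i,\phi_i)$ lie in the domain of Beilinson's height pairing (§2), and*
$$\mathrm{vol}^\natural(L)\,\big\langle\Theta(\varphi_1,\phi_1),\Theta(\varphi_2,\phi_2)\big\rangle=\frac{L'(\frac12,\pi)}{b_{2r}(0)}\prod_v\mathfrak Z^\natural_v(\bar\varphi_{1v},\varphi_{2v},\phi_{1v}\otimes\bar\phi_{2v}).$$

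The volume, the positive constant $b_{2r}(0)$, and the normalized doubling integrals $\mathfrak Z_v^\natural$ are those of [LL1, §§2–3]. We use Gaussians at the infinite places, where these integrals are nonzero.

Every tempered local $L$-packet has a generic member, so genericity does not restrict the local parameters. The generic members are also those used to define Disegni's Theta cycles [Dis].

**Corollary B.** *Let $\Pi$ be a conjugate self-dual cuspidal automorphic representation of $\mathrm{GL}_{2r}(\mathbb A_E)$ whose archimedean components are induced from $\arg^{n-1}\boxtimes\arg^{n-3}\boxtimes\dots\boxtimes\arg^{1-n}$. If $\operatorname{ord}_{s=1/2}L(s,\Pi)=1$, there are an incoherent $V$ and an irreducible representation $\sigma$ of $H(\mathbb A_f)$ with base change $\Pi_f$ such that*
$$\operatorname{Hom}_{H(\mathbb A_f)}\Big(\sigma,\varinjlim_L\mathrm{CH}^r(X_L)^0_{\mathbb C}\Big)\neq0 .$$

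This is the lower bound in the Beilinson–Bloch conjecture [LL1, Conjecture 1.1] for $\sigma$, with no hypothesis on $E$ or $\Pi$ at any finite place. By [NT] it applies to $\mathrm{Sym}^{2r-1}A_E$ for every modular elliptic curve $A/F$ without CM, whatever its reduction.

We do not treat $F=\mathbb Q$, nongeneric members of the packet, or the upper bound on the rank.

**Method.** We construct test functions for which the local heights at a bad place vanish or form a theta series of a coherent hermitian space. Such a series is orthogonal to $\pi$. For curves this strategy is due to Yuan–Zhang–Zhang [YZZ] and Liu [Liu2]. In higher dimension, special cycles meet the nonbasic Newton strata even at nonsplit places.

The new results are Proposition 3.2 and Theorem 4.1. The first gives test functions that detect $\pi_v$ and transform by a character that cannot occur in the relevant cohomology of those strata. The second computes the remaining contribution on the generic fibre.

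## 2. Notation and quoted results

We follow the notation of [LL1]. Write $\omega$ for the Weil representation and $T(x)$ for the Gram matrix of $x\in V^r$. The standard generators $\mathsf m(a)$, $\mathsf n(b)$, $\mathsf w$ of $G$ act by $\phi\mapsto|\det a|_E^r\phi(xa)$, by $\psi(\operatorname{tr}bT(x))$, and by a multiple of the Fourier transform.

Let $Z_T(\phi)$ be the weighted special cycle, and put
$$Z_T(g,\phi)=\omega(g_\infty)\phi^0_\infty(T)\cdot Z_T(\omega(g_f)\phi),$$
where $\phi^0_\infty$ is the Gaussian. Call $\phi_1,\phi_2\in\mathscr S(V_v^r)$ *transversal* if $(x_1,x_2)$ is an $E_v$-basis of $V_v$ whenever $x_i\in\operatorname{supp}\phi_i$.

**Local theta correspondence** ([LL1, Remark 3.5, Proposition 3.6 and its proof]; [Pau] for real places). For finite $v$, the representation $\sigma_v=(\bar\pi_v\otimes\omega_v)_{G(F_v)}$ is irreducible and admissible. Write $\theta(\varphi,\phi)\in\sigma_v$ for the image of $\bar\varphi\otimes\phi$. The integral $\mathfrak Z^\natural_v$ is a nonzero multiple of the convergent integral
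$$\int_{G(F_v)}\overline{\langle g\varphi_1,\varphi_2\rangle}\,\langle\omega(g)\phi_1,\phi_2\rangle\,dg.\tag{2.1}$$
It induces a nondegenerate invariant sesquilinear form on $\sigma_v$. At every place, the theta lift of $\pi_v$ to any other hermitian space of rank $n$ is zero. Hence *theta functions of coherent spaces of rank $n$ are orthogonal to $\pi$.*

**Modularity** ([Rau, Corollary B] and [LL1, Proposition 4.7]). The series $Z(g,\phi)=\sum_TZ_T(g,\phi)$ is a holomorphic automorphic form with values in a finite-dimensional subspace of $\mathrm{CH}^r(X_L)_{\mathbb C}$.

**Heights** ([Bei, §§2, 4]; [LL1, §6 and Appendix B]). Let $\breve E_u$ be the completed maximal unramified extension of $E_u$. Call a cycle *$\ell$-trivial* if its class in $H^{2r}(X_{L,\breve E_u},\mathbb Q_\ell(r))\otimes_{\mathbb Q}\mathbb C$ vanishes for all finite $u\nmid\ell$.

Beilinson's pairing is a hermitian pairing on rational equivalence classes of $\ell$-trivial cycles. Its values lie a priori in $\mathbb C\otimes_{\mathbb Q}\mathbb Q_\ell$. For disjoint cycles it is a sum $\sum_u\langle Z_1,Z_2\rangle_u$ of local terms. For finite $u\nmid\ell$,
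$$\langle Z_1,Z_2\rangle_u=\log q_u\int_{Z_1}\gamma .\tag{2.2}$$
Here $\gamma\in H^{2r-1}((X_L\setminus|Z_2|)_{\breve E_u},\mathbb Q_\ell(r))\otimes\mathbb C$ has coboundary the class of $\bar Z_2$, and $\int$ is the trace to $H^1(\breve E_u,\mathbb Q_\ell(1))=\mathbb Q_\ell$. This extends the pairing of [LL1], where triviality is required over $E_u$.

At archimedean places and places of good reduction, the local terms are defined for all disjoint homologically trivial cycles. In the latter case, which includes $u\mid \ell$, they are intersection numbers on the smooth model.

Vanishing in $\mathbb C\otimes_{\mathbb Q}\mathbb Q_\ell$ can be tested under all embeddings $\mathbb Q_\ell\hookrightarrow\mathbb C$. We fix an arbitrary embedding and extend all coefficients along it.

## 3. Test functions

In this section we fix a finite place $v$ and omit it from the notation. Let $\varpi$ be a uniformizer of $F$. Let $\Psi:\omega\to\pi\otimes\sigma$ be the surjection corresponding to $\theta$, and put $\sigma(\phi)=\{\theta(\varphi,\phi):\varphi\in\pi\}$.

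Let $w$ be a place above $v$. For a totally isotropic subspace $W\subset V_w$, let $P_W\subset H$ be its stabilizer, with unipotent radical $N_W$. If $v$ splits, then $H=\mathrm{GL}(V_w)$ and every subspace of $V_w$ is isotropic.

**Definition 3.1.** A function $\phi\in\mathscr S(V^r)$ is *cuspidal at $w$* if there are a compact open subgroup $B\subset H$ and a smooth character $\chi$ of $B$ such that:

1. $\omega(h)\phi=\chi(h)\phi$ for $h\in B$;
2. $\chi$ is nontrivial on $B\cap N_W$ for each nonzero isotropic $W\subset V_w$ orthogonal to some $x\in\operatorname{supp}\phi$;
3. if $v$ is nonsplit, $T(x)$ is nonsingular on $\operatorname{supp}\phi$.

**Proposition 3.2.** *Let $\pi$ be tempered and generic. There are transversal $\phi_1,\phi_2$ such that $\sigma(\phi_1)$ is not orthogonal to $\sigma(\phi_2)$ and $\phi_1$ is cuspidal at $w$. If $v$ splits, $\phi_2$ can in addition be taken cuspidal at $\bar w$.*

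The proof uses Howe's approximation of Whittaker functionals by characters of compact open subgroups, and the familiar transfer from Whittaker to Bessel functionals under theta lifting. We also use the following case of [BZ, Theorem 6.9].

**(V)** Let a unipotent $p$-adic group act on an $l$-sheaf, algebraically on the base, and let $\xi$ be a character of it. Suppose that each point of a closed invariant set is fixed by an element that acts trivially on the stalk and has $\xi\ne1$. Then that set supports no nonzero $\xi$-equivariant distribution.

### 3.1. The nonsplit case

Fix a nontrivial character $\psi_0$ of $E/O_E$. By genericity there are $\alpha\in F^\times$ and a nonzero functional $\lambda$ on $\pi$ with
$$\lambda\circ\mathsf n(b)\mathsf m(a)=\psi(\alpha b_{rr})\,\psi_0\Big(-\sum a_{i,i+1}\Big)\lambda$$
for upper unipotent $a$. Write
$$V=I\oplus Ee_r\oplus Ee'\oplus I^*.$$
Here $I$ and $I^*$ are isotropic, with dual bases $e_1,\dots,e_{r-1}$ and $f_1,\dots,f_{r-1}$. The vectors $e_r,e'$ are an orthogonal basis of $(I\oplus I^*)^\perp$, with $(e_r,e_r)=\alpha$.

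Put $x_0=(e_1,\dots,e_r)$. Since $x_0^\perp=I\oplus Ee'$, every isotropic subspace of $x_0^\perp$ lies in $I$.

Let $N$ be the unipotent radical of the stabilizer of the flag $\langle e_1\rangle\subset\dots\subset I$, and let $\bar Q$ be the opposite parabolic. Put
$$\mu(h)=\sum_{i<r}(he_{i+1},f_i),\qquad \xi=\psi_0\circ\mu|_N .$$
For $z=e_j+\sum_{i<j}c_ie_i\in I$ and $c\in E$, define $\nu_{z,c}\in N$ by
$$y\mapsto y+(y,z')z-(y,z)z'-\tfrac12(z',z')(y,z)z,$$
where $z'=\bar cf_{j+1}$ if $j<r-1$, and $z'=\bar c\alpha^{-1}e_r$ if $j=r-1$. It sends $e_{j+1}$ to $e_{j+1}+cz$ and fixes the other $e_i$. So $\xi(\nu_{z,c})=\psi_0(c)$.

**Step 1: a Bessel functional.** The $\sigma$-valued distribution $D=(\lambda\otimes1)\Psi$ is nonzero. It is supported on $T(x)=\operatorname{diag}(0,\dots,0,\alpha)$.

A linearly dependent $x$ in this set satisfies $x_j=\sum_{i<j}c_ix_i$ for some $j<r$. It is therefore fixed by the operations $x_{j+1}\mapsto x_{j+1}+c(x_j-\sum c_ix_i)$. By (V), $D$ is not supported on dependent tuples.

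By Witt's theorem, the independent tuples in this set form the orbit $Hx_0$. Its stabilizer $H_{x_0}$ is unimodular. Frobenius reciprocity gives a nonzero functional $\mathfrak b$ on $\sigma$ such that
$$\langle D\phi,s\rangle=\int_{H/H_{x_0}}\phi(hx_0)\,\overline{\mathfrak b(h^{-1}s)}\,dh\tag{3.1}$$
for $\phi$ supported on independent tuples. For $\nu\in N$ we have $\nu x_0=x_0a$, with $a$ upper unipotent and $\sum a_{i,i+1}=\mu(\nu)$. Hence $\mathfrak b(\nu s)=\xi(\nu)\mathfrak b(s)$.

**Step 2: choice of $\phi_2$.** We claim that the nonzero $G$-map $\beta=(1\otimes\mathfrak b)\Psi:\omega\to\pi$ is not supported on
$$\Sigma=\{x:(x_0,x)\text{ is not a basis}\}.$$

Write $x=\sum_{i<r}(e_ip_i+f_iq_i)+e_rt_0+e't$, with row vectors $p_i,q_i,t_0,t\in E^r$. Then $\Sigma$ is given by $\det(q_1,\dots,q_{r-1},t)=0$.

Take the Fourier transform in the $p_i$, with dual variables $p_i^*$. In this mixed model, $\omega$ is the space of compactly supported sections of a sheaf with stalk $\mathscr S(E^r\times E^r)$. The base consists of tuples $\varepsilon=(q_i,p_i^*)_{i<r}$ in the skew-hermitian space $E^{2r}$. The group $G$ acts on the base in the standard way. The element $\mathsf w$ interchanges $q$ and $p^*$ up to sign, and acts by Fourier transform in $(t_0,t)$.

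Let $Y$ be the support of $\beta$ in the base. It is $G$-stable. The subgroup of $N$ fixing $I^\perp$ pointwise acts on the stalk at $\varepsilon$ by the character given by the Gram matrix of $\varepsilon$. Since $\xi$ is trivial on this subgroup, $Y$ consists of isotropic tuples.

Suppose that $\beta$ is supported on $\Sigma$. Over the open set
$$O=\{\det(q_i\,{}^t\bar p_j^*)_{i,j}\ne0\}$$
we have $E^r=\langle q\rangle\oplus\langle p^*\rangle^\perp$. There $\beta$ is supported on $t\in\langle q\rangle$. By $\mathsf w$-equivariance, its Fourier transform is supported on $t\in\langle p^*\rangle$. So $\beta$ is invariant under translating $t$ by continuous sections of the line $\langle p^*\rangle^\perp$. Large translations move any test function off the support, so $Y\cap O=\emptyset$.

The independent isotropic tuples form a single $G$-orbit. It meets $O$, as one sees by taking $q_i=p_i^*$ to be standard basis vectors. Thus $Y$ consists of dependent tuples.

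View $\varepsilon\in Y$ as a conjugate-linear map $I\to E^{2r}$. It kills some $z$ as above. Then $\nu_{z,c}$ fixes $\varepsilon$. It acts trivially on the stalk, because its translation and phase terms are multiples of $\varepsilon(z)$ or its conjugate. By (V), $\beta=0$, a contradiction.

So we may choose $\phi_2$ supported off $\Sigma$, and $s\in\sigma(\phi_2)$, with $\mathfrak b(s)\ne0$. Let $\mathcal U$ be the open set of $r$-dimensional subspaces complementary to the spans of all $x\in\operatorname{supp}\phi_2$. It contains $\langle x_0\rangle$.

**Step 3: choice of $(B,\chi)$.** Let $\mathcal L$ be the lattice spanned by our basis, and put $\Gamma_m=H\cap(1+\varpi^m\operatorname{End}\mathcal L)$. Let $d\in H$ multiply $e_i$ by $\varpi^{-2(r-i)}$, multiply $f_i$ by $\varpi^{2(r-i)}$, and fix $e'$. Put
$$B=d^m\Gamma_md^{-m},\qquad\chi=\psi_0\circ\mu|_B .$$
Since $\chi(d^mkd^{-m})=\psi_0(\varpi^{-2m}\mu(k))$, this is a character. It equals $\xi$ on $B\cap N$ and is trivial on $B\cap\bar Q\subset\Gamma_m$. The group $B$ is the product of these two subgroups in either order.

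For large $m$ the following hold:

1. $B\cap\bar Q$ fixes $s$;
2. $B\langle x_0\rangle=(B\cap\bar Q)\langle x_0\rangle\subset\mathcal U$;
3. $\chi|_{B\cap N_W}\ne1$ for every nonzero $W\subset I$.

Only the last needs proof. Take $j$ minimal with $W\subset\langle e_1,\dots,e_j\rangle$, and $z\in W$ with leading term $e_j$. Then $\nu_{z,c}\in N_W$, so $\mu:\operatorname{Lie}N_W\to E$ is surjective. By compactness of the Grassmannians of $I$, there is an $m_0$, independent of $W$, with
$$\mu(\operatorname{Lie}N_W\cap\operatorname{End}\mathcal L)\supset\varpi^{m_0}O_E.$$
For $\zeta\in\operatorname{Lie}N_W\cap2\varpi^m\operatorname{End}\mathcal L$, we have $\exp \zeta=1+\zeta+\zeta^2/2\in\Gamma_m$ and $\mu(\exp \zeta)\equiv\mu(\zeta)\bmod\varpi^{2m}$. So for large $m$, $\psi_0(\varpi^{-2m}\mu)$ is nontrivial on every $\Gamma_m\cap N_W$. Since $d$ preserves $I$, the third property follows.

**Step 4: choice of $\phi_1$.** The isotropic $W$ with $\chi|_{B\cap N_W}=1$ form a $B$-stable set, which is therefore compact. The tuples orthogonal to some such nonzero $W$ thus form a closed $B$-stable set, and it misses $x_0$.

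Let $e_\chi$ be the $(B,\chi)$-projector. Put $\phi_1=e_\chi\mathbf 1_\Omega$ for a small compact open neighbourhood $\Omega$ of $x_0$. Then $\phi_1$ is transversal to $\phi_2$ and satisfies conditions 1 and 2 of Definition 3.1. The factorization of $B$ gives
$$\mathfrak b(e_\chi s)=\mathfrak b(s)\ne0.\tag{3.2}$$
By (3.1), $\langle D\phi_1,s\rangle=\langle D\mathbf 1_\Omega,e_\chi s\rangle\neq0$ for small $\Omega$. Hence the vector $\varphi_0=(1\otimes\langle\cdot,s\rangle)\Psi\phi_1\in\pi$ is nonzero.

It remains to arrange condition 3. By temperedness, $b\mapsto\langle\mathsf n(b)\varphi_0,\varphi_0\rangle$ is bounded by a multiple of Harish-Chandra's function $\Xi(\mathsf n(b))$. This function is square integrable in $b$. Indeed, it is integrable after division by a power of the logarithmic norm [Wal, Proposition II.4.5], and it decays exponentially in that norm because $G$ has compact centre.

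So the spectral measure of $\varphi_0$ under the $\mathsf n(b)$ is absolutely continuous. Some compact open set $\mathcal T$ of nonsingular hermitian matrices therefore has positive measure. Multiply $\phi_1$ by $\mathbf 1_{\mathcal T}(T(x))$. This replaces $\varphi_0$ by a nonzero spectral projection and preserves the other properties. ∎

### 3.2. The split case

Write $V_w=F^n$, with basis $e_i$ and dual basis $e_i^*$. Write $x=(a,b)\in M_{n\times r}\times M_{r\times n}$, so that $hx=(ha,bh^{-1})$. Let $\psi_0$ have conductor $O_F$. Define partial Fourier transforms, with values in $\mathscr S(M_n)$, by
$$\mathcal F_1\phi\begin{pmatrix}c\\ b\end{pmatrix}=\int\phi(a,b)\psi_0(\operatorname{tr}ca)\,da,\qquad \mathcal F_2\phi\begin{pmatrix}a& c\end{pmatrix}=\int\phi(a,b)\psi_0(-\operatorname{tr}bc)\,db .$$
Each turns $\omega$ into the unitary action of $\mathrm{GL}_n\times\mathrm{GL}_n$ by left and right multiplication.

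By (2.1), $\Psi$ is nonzero on $\mathcal F_i^{-1}C_c^\infty(\mathrm{GL}_n)$, and hence surjective there. Suppose that $\phi\neq0$ is $(B,\chi)$-equivariant and that $\mathcal F_i\phi$ is supported on one $B$-orbit in $\mathrm{GL}_n$. Its $G$-translates then span the $(B,\chi)$-part of this subspace. Therefore $\sigma(\phi)=\sigma^{B,\chi}$.

Define a matrix $\mu$ by $\mu e_i=e_{i+1}$ and $\mu e_n=0$. Put
$$B=1+\varpi^mM_n(O_F),\qquad\chi(h)=\psi_0(\varpi^{-2m}\operatorname{tr}\mu h).$$
The representation $\sigma$ is generic, being $\pi$ up to duality and twist. The argument for (3.2), with a Whittaker functional and $d=\operatorname{diag}(\varpi^{2i})$, shows that $\sigma^{B,\chi}\ne0$ for large $m$.

Let $y_2$ be the matrix with columns $e_{r+2},\dots,e_n,e_1,e_2,\dots,e_{r+1}$. Define
$$\mathcal F_1\phi_1=\chi\mathbf 1_B,\qquad\mathcal F_2\phi_2(y)=(\chi^{-1}\mathbf 1_B)(yy_2^{-1}).$$
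Both functions are $(B,\chi)$-equivariant, so $\sigma(\phi_1)=\sigma(\phi_2)=\sigma^{B,\chi}$. Fourier inversion gives the following congruences modulo $\varpi^m$ on their supports:
$$\begin{aligned}\phi_1:&\quad\varpi^{2m}a\equiv(e_2,\dots,e_{r+1}),& b&\equiv(e^*_{r+1},\dots,e^*_n);\\ \phi_2:&\quad a\equiv(e_{r+2},\dots,e_n,e_1),&\varpi^{2m}b&\equiv(e_1^*,\dots,e_r^*).\end{aligned}$$
Thus $\phi_1$ and $\phi_2$ are transversal.

If $W\subset F^n$ and $\chi|_{B\cap N_W}=1$, then the reduction of $W\cap O_F^n$ is $\mu$-stable. A nonzero stable subspace contains $e_n$, so $W\not\subset\ker b$ on $\operatorname{supp}\phi_1$. This is cuspidality of $\phi_1$ at $w$.

A proper stable subspace does not contain $e_1$, so $W\not\supset\operatorname{im}a$ on $\operatorname{supp}\phi_2$. Passing to annihilators, this is cuspidality of $\phi_2$ at $\bar w$. ∎

## 4. Local heights at an arbitrary finite place

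Let $u\nmid\ell$ be a finite place of $E$, above $v$ and $p$, and put $w=\bar u$. If $v$ is nonsplit, let $V'$ be the totally positive definite hermitian space over $E$ that agrees with $V$ away from $v$, and put $H'=\mathrm U(V')$.

**Theorem 4.1.** *Let $\phi_v$ be cuspidal at $w$ and fixed by $L_v$, where $L=L_vL^v$. Let $U$ be $X_L$, or the complement of finitely many special cycles $Z(x)$ with $x_v$ in the support of an $L_v$-invariant function transversal to $\phi_v$. Let $\gamma\in H^{2r-1}(U_{\breve E_u},\mathbb Q_\ell(r))\otimes\mathbb C$.*

1. *If $v$ splits, then $\int_{Z_T(\phi_v\otimes\phi^v)}\gamma=0$.*
2. *If $v$ is nonsplit, there are finitely many $h_j\in H(\mathbb A_f^v)$ and $\phi'_j\in\mathscr S((V'_v)^r)$, supported where $T(x')$ is nonsingular, such that*
$$\int_{Z_T(\phi_v\otimes\phi^v)}\gamma=\sum_j\ \sum_{x'\in (V')^r,\ T(x')=T}\phi'_j(x')\,\phi^v(h_j^{-1}x').$$

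*These identities hold for all totally positive definite $T$ and all $L^v$-invariant $\phi^v$.*

We may shrink $L$ and replace $\breve E_u$ by a finite extension $K$, since this only rescales the integrals. So we assume that $L^v$ is small, and that $L_v\subset\ker\chi$ is normal in $B$. In the rest of this section, $X_L$ denotes the Berkovich space over $K$, and analytic domains are strict.

### 4.1. Cohomology of locally closed subsets

Let $Y$ be a smooth separated $K$-analytic space, and let $\nu:Y_{\text{ét}}\to|Y|$ be the natural map of sites. For $D\subset|Y|$ locally closed, put
$$\mathcal G_Y=R\varprojlim_mR\nu_*\mathbb Z/\ell^m(r),\qquad \mathsf H^j_c(D)=H_c^j(D,\mathcal G_Y|_D)\otimes_{\mathbb Z_\ell}\mathbb C .$$
This is sheaf cohomology on a locally compact space, so excision and Mayer–Vietoris sequences hold. For compact $D$, it is the direct limit of $H^j(D',\mathbb Z_\ell(r))\otimes\mathbb C$ over the compact analytic domains $D'$ that are neighbourhoods of $D$.

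Let $Z$ be smooth of dimension $r-1$, with a morphism to $Y$ that induces a proper map $|Z|\to D$. Pullback and trace define $\int_Z:\mathsf H_c^{2r-1}(D)\to\mathbb C$.

**Lemma 4.2.**

1. *For a finite étale Galois cover $f$, $\mathsf H_c^j(D)$ is the space of invariants in $\mathsf H^j_c(f^{-1}D)$.*
2. *If $Y$ is proper and $D$ is a compact analytic domain, $\mathsf H_c^j(D)$ is finite-dimensional.*
3. *If $D$ lies in a smooth closed analytic subspace $Z$ of dimension $d$, then $\mathsf H^j_c(D)=0$ for $j>2d+1$.*
4. *If $D$ maps continuously to a profinite set and $\mathsf H_c^j$ vanishes on every fibre, then $\mathsf H_c^j(D)=0$.*
5. *If a locally pro-$p$ group acts continuously on $Y$ and preserves a closed set $D$, it acts smoothly on $\mathsf H_c^j(D)$.*

*Proof.* The trace map gives (1). Topological proper base change gives (4).

(2) Choose a formal model on which $D$ is the tube of an open set. Let $\rho=\max|f_i|$, for local generators $f_i$ of an open ideal defining the complement. The domains $D_\epsilon=\{\rho\ge\epsilon\}$, with $\epsilon\to1$, are cofinal among neighbourhoods of $D$. They are fibres of the family
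$$\{(y,t):|\varpi_K|\le|t|\le\rho(y)\},$$
which is smooth, separated and quasi-compact over an annulus.

For such a morphism $f$, the sheaves $R^jf_!\mathbb F_\ell$ are constructible [Hub, Theorem 6.2.2]. By base change and Poincaré duality, the geometric mod $\ell$ Betti numbers of $D_\epsilon$ are bounded. Since $\operatorname{cd}_\ell K=1$, the ranks of $H^j(D_\epsilon,\mathbb Z_\ell(r))$ are bounded too. A direct limit of vector spaces of bounded dimension is finite-dimensional.

(3) By étale coordinates and [Ber1, Theorem 3.4.1], the germ of $(Y,Z)$ at a point of $Z$ is that of $(Z\times\mathbb A^c,Z\times0)$. Discs are acyclic, so $\mathcal G_Y|_Z=\mathcal G_Z$.

A compactly supported class on an open subset of $Z$ comes from $R\varprojlim R\Gamma_c(O,\mathbb Z/\ell^m(r))$ for some relatively compact open $O$. These complexes vanish above degree $2d+1$ [Ber1, §5.3], and their top cohomology groups form a surjective system. This proves the claim for open subsets of $Z$. Excision gives the general case.

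(5) Any class is represented in $H^j(D_1,D_2;\mathbb Z_\ell(r))\otimes\mathbb C$, for compact analytic domains $D_2\subset D_1$. An open pro-$p$ subgroup stabilizes both domains and acts trivially on the finite groups $H^*(D_i,\mathbb F_\ell(r))$ [Ber2, §§5–7]. By dévissage it acts on each $H^j(D_1,D_2;\mathbb Z/\ell^m(r))$ through an $\ell$-group, and hence trivially. ∎

### 4.2. The Hodge–Tate map

Fix the auxiliary CM abelian variety $A_0$ of [LL1, §5], with good reduction over $K$. By [LL1, Lemmas 5.2, 5.4], $X_L$ parametrizes polarized abelian varieties $A$ with $E$-action, up to isogeny, with an $L$-orbit of isometries
$$V_f\cong\operatorname{Hom}_E(\hat VA_0,\hat VA).$$
The cycle $Z(x)$ parametrizes in addition a quasi-homomorphism $A_0^r\to A$ realizing an element of $Lx$.

There is an embedding $\tau:E\to K$, inducing $w$, with $\operatorname{Lie}(A_0)_\tau=0$ and $\dim\operatorname{Lie}(A)_\tau=1$. At embeddings other than $\tau$ and $\bar\tau$, the signature of $A$ is that of $A_0^n$.

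Every geometric point has good reduction. Indeed, the Lie algebra of a nonzero toric part would contain every embedding of $E$, whereas $\operatorname{Lie}A$ misses one because $F\ne\mathbb Q$.

At a geometric point over $C$, the $\tau$-component of the Hodge–Tate subspace $\operatorname{Lie}(A)(1)\subset V_pA\otimes C$ determines a line $y\subset V_w\otimes_\tau C$. The $\bar\tau$-component corresponds to $y^\perp$. By [CS, §2.1], this gives a continuous $H(F_v)$-equivariant map
$$X_\infty=\varprojlim_{L_v}|X_L|\longrightarrow|\mathbb P(V_w)_K| .$$

Let $\Delta\subset|X_L|$ be the image of the set where $y\perp x$ for some $x\in\operatorname{supp}\phi_v$. It is compact and $B$-stable. By functoriality of the Hodge–Tate filtration, it contains all the cycles $Z_T(\phi_v\otimes\phi^v)$. No line is orthogonal to a basis, so $\Delta\subset U$.

Let $W(y)$ be the smallest $E_w$-subspace of $V_w$ whose scalar extension contains $y$. Let $X_L^k$ be the locus where $W(y)$ is isotropic of dimension $k$, and put $X_L^{\le k}=\bigcup_{i\le k}X_L^i$. Let $X_L^b$ be the locus where $W(y)$ is not isotropic. It is empty if $v$ splits.

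**Lemma 4.3.** *Each $X_L^{\le k}$ is a compact analytic domain. At points of $X_L^b$, the reductions $\bar A[p^\infty]$ and $\bar A_0[p^\infty]^n$ are $E$-linearly isogenous.*

*Proof.* On the Fargues–Fontaine curve, the vector bundle of the isocrystal of $\bar A$ is the modification of $V_pA\otimes\mathcal O$ along the Hodge–Tate subspace [SW, §5.1]. Form the bundle of $E$-linear maps from the bundle of $A_0$ to that of $A$. Its components away from $v$ are trivial.

Its $w$-component $\mathcal E$ is a bundle on the curve of $E_w$. It is obtained from $V_w\otimes\mathcal O$ by allowing a simple pole along $y$ at $\infty_\tau$. If $v$ is nonsplit, one also requires the value at $\infty_{\bar\tau}$ to lie in $y^\perp$.

Let $W=W(y)$ have dimension $k$. The modification of $W\otimes\mathcal O$ along $y$ has degree one and nonnegative slopes. A quotient $\mathcal O$ would give a nonzero rational linear form on $W$ killing $y$. So this modification is $\mathcal O(1/k)$. On $X_L^k$ we obtain
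$$\mathcal E\cong\begin{cases}\mathcal O(1/k)\oplus\mathcal O^{n-k}&v\text{ split},\\ \mathcal O(1/k)\oplus\mathcal O^{n-2k}\oplus\mathcal O(-1/k)&v\text{ nonsplit}.\end{cases}$$

Conversely, suppose that $v$ is nonsplit and that the degree zero bundle $\mathcal E$ is nontrivial. Its positive-slope part $\mathcal F$ is nonzero. It is isotropic, because the hermitian form takes values in $\mathcal O$.

The subsheaf $\mathcal F\cap(V_w\otimes\mathcal O)$ has colength at most one in $\mathcal F$, and so has degree $\ge0$. As a subsheaf of a trivial bundle it must equal $W'\otimes\mathcal O$ for a subspace $W'$, and the colength is exactly one. Then $W'$ is isotropic and contains $W(y)$. Hence $\mathcal E$ is trivial on $X_L^b$, which proves the second assertion.

The Newton polygons thus form a chain, becoming more special as $k$ increases, with that of $X_L^b$ last. By semicontinuity, $X_L^{\le k}$ is the preimage of the tube of a Zariski open set in the special fibre of a Siegel moduli scheme. ∎

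### 4.3. The strata $X^k_L$ do not contribute

**Lemma 4.4.** *Neither $\chi$ nor $\chi^{-1}$ occurs in $\mathsf H^j_c(\Delta\setminus X_L^b)$.*

*Proof.* By excision it suffices to treat $\Delta\cap X_L^k$. By Lemmas 4.2(1), 4.2(2) and 4.3,
$$M=\varinjlim_{L_v}\mathsf H^j_c(X_L^k)$$
is an admissible representation of $H(F_v)$.

The map $y\mapsto W(y)$, from $X^k_\infty$ to the compact homogeneous space of isotropic $k$-dimensional subspaces, is equivariant. It is continuous because its graph is closed. So $M$ is the space of sections of an equivariant sheaf, and $M=\operatorname{Ind}_{P_W}^{H(F_v)}M_W$ for the stalk $M_W$. Since $M_W^{L_v\cap P_W}$ embeds in $M^{L_v}$, the representation $M_W$ of $P_W$ is admissible.

Boyer's lemma [Boy, Lemme 13.2.3] now shows that $N_W$ acts trivially on $M_W$. We recall the proof. Take a small compact open subgroup $Q=Q_0N_0$ of $P_W$, with $Q_0$ in a Levi factor and $N_0\subset N_W$. Take $t$, central in the Levi factor, that expands $N_0$. The spaces $M_W^{t^iQt^{-i}}\subset M_W^Q$ have the same finite dimension, so they coincide. Thus $M_W^Q$ is fixed by $\bigcup_it^iN_0t^{-i}=N_W$.

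Finally, $y\perp x$ if and only if $W(y)\perp x$. The $W$ orthogonal to some element of $\operatorname{supp}\phi_v$ form finitely many open $B$-orbits. Summing over representatives of these orbits,
$$\mathsf H_c^j(\Delta\cap X_L^k)\hookrightarrow\bigoplus_W\operatorname{Ind}_{B\cap P_W}^BM_W .$$
Since $\chi$ is nontrivial on each $B\cap N_W$, Frobenius reciprocity proves the lemma. ∎

The integrals over the cycles $Z_T(\phi_v\otimes\phi^v)$ factor through the $\chi^{\pm1}$-part of $\mathsf H_c^{2r-1}(\Delta)$. By Lemma 4.4, that part of $\gamma|_\Delta$ comes from a class
$$\gamma_c\in\mathsf H_c^{2r-1}(\Delta\cap X_L^b).$$
We may therefore replace $\gamma$ by $\gamma_c$. This proves Theorem 4.1(1). From now on $v$ is nonsplit, and we may assume $X_L^b\ne\emptyset$.

### 4.4. Uniformization of the basic locus

We need Rapoport–Zink uniformization [RZ, Chapter 6] only on the generic fibre. We recall the argument, to make clear that it applies for every $p$.

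At a point of $X_L^b$, the reduction $\bar A$ is $E$-isogenous to $\bar A_0^n$. To see this, spread $\bar A$ out over a normal variety over a finite field, keeping the Newton polygons constant. At a closed point, the ratio of the Frobenius endomorphisms of $\bar A$ and $\bar A_0$ is a unit at all finite places by Lemma 4.3, and has archimedean absolute value one. It is thus a root of unity of bounded order. By Chebotarev's theorem, $\operatorname{Hom}_E(V_\ell\bar A_0,V_\ell\bar A)$ has finite monodromy. The isogeny theorem of Tate, Zarhin and Mori gives the claim.

The hermitian space $\operatorname{Hom}_E(\bar A_0,\bar A)_{\mathbb Q}$ is positive definite and agrees with $V$ away from $v$, so it is isometric to $V'$. Fix one such reduction $\mathbf A$ over $\bar{\mathbb F}_p$. Every other one has an $E$-linear quasi-isogeny to $\mathbf A$ preserving polarizations, and it is unique up to $H'(F)$.

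Let $\mathcal M$ classify deformations of $\mathbf A[v^\infty]$ up to quasi-isogeny, to which the $E_v$-action and polarization lift with our signature, together with an $L_v$-level structure. It is constructed from the Rapoport–Zink space without additional structure [RZ, Theorem 2.16]. In its generic fibre, take the preimage under the étale period map of the locus of $E$-stable Lagrangian filtrations of this signature. Then add level structure, using an $L_v$-stable lattice.

The group $J=H'(F_v)$ acts continuously on $\mathcal M$ [Far, §§2.3, 4.4]. The $\tau$-component of the Hodge filtration gives an equivariant étale map from $\mathcal M$ to the space of hyperplanes in $V'_v\otimes_\tau K$.

At the other places above $p$, the Hodge filtration is determined by the $E$-action. So the Serre–Tate and Grothendieck–Messing theorems give an étale map
$$H'(F)\backslash\big(\mathcal M\times H(\mathbb A_f^v)/L^v\big)\longrightarrow X_L^b .$$
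It is bijective on geometric points by the preceding paragraphs, and hence is an isomorphism.

Let $h_j$ represent the finite set $H'(F)\backslash H(\mathbb A_f^v)/L^v$. The stabilizers of the cosets $h_jL^v$ are discrete torsion-free subgroups of $J$. We obtain a surjective local isomorphism
$$q:\coprod_j\mathcal M\times\{h_j\}\to X_L^b.$$

Let $x'\in(V'_v)^r$ have nonsingular Gram matrix. Let $\mathcal M(x')$ be the locus where the hyperplane contains $x'$. It is empty, or smooth and closed of dimension $r-1$. It is exactly the locus where $x'$ lifts to a quasi-homomorphism of $p$-divisible groups.

The Tate realization of this lift is a locally constant function $x:\mathcal M(x')\to L_v\backslash V_v^r$, with $T(x)=T(x')$. Let $\mathcal M(x',\phi_v)$ be $\mathcal M(x')$ weighted by $\phi_v(x)$. By the Serre–Tate theorem,
$$q^*Z_T(\phi_v\otimes\phi^v)\big|_{\mathcal M\times\{h_j\}}=\sum_{x'\in(V')^r,\ T(x')=T}\phi^v(h_j^{-1}x')\,\mathcal M(x',\phi_v).\tag{4.1}$$

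### 4.5. End of the proof of Theorem 4.1

The preimage of $\Delta$ in each copy of $\mathcal M$ is the same closed $J$-stable set $\tilde\Delta$, since it is defined by the Hodge–Tate period. We claim that
$$\mathsf H_c^{2r}(O)=0\quad\text{for every open }O\subset\tilde\Delta.\tag{4.2}$$

For $z\in\mathcal M$, let $R(z)\subset V'_v$ be the subspace of rational vectors in the hyperplane at $z$. A map of rational Tate modules preserving Hodge–Tate filtrations comes from a quasi-homomorphism over $O_C$ [SW, Theorem B]. Hence $\dim R(z)\ge r$ on $\tilde\Delta$.

Stratify $O$ by the upper semicontinuous function $\dim R$. On each stratum, $R$ is a continuous map to a profinite Grassmannian. Each fibre lies in the preimage of a linear space of codimension at least $r$, and so in a smooth closed subspace of dimension at most $r-1$. Now (4.2) follows from Lemma 4.2(3), (4) and excision.

Cover $\Delta\cap X_L^b$ by open sets over which $q$ has a section. By (4.2) and Mayer–Vietoris, $\gamma_c$ is a finite sum of classes compactly supported in these sets. Therefore
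$$\gamma_c=\sum_jq_*\gamma_j\qquad\text{with }\gamma_j\in\mathsf H_c^{2r-1}(\tilde\Delta).$$
Put
$$\phi'_j(x')=\int_{\mathcal M(x',\phi_v)}\gamma_j$$
if $T(x')$ is nonsingular, and $\phi_j'(x')=0$ otherwise. The formula of the theorem follows from (4.1). It remains to show that $\phi'_j$ is a Schwartz function.

*Support.* If $\phi'_j(x')\ne0$, then $T(x')$ lies in $T(\operatorname{supp}\phi_v)$, a compact set of nonsingular matrices. Moreover, $\mathcal M(x',\phi_v)$ meets a fixed compact set supporting $\gamma_j$. The universal quasi-isogeny has bounded denominator on that set. The lift of $x'$ also has bounded denominator, because its Tate realization lies in $\operatorname{supp}\phi_v$. So $x'$ is bounded.

*Local constancy.* By Lemma 4.2(5), $\phi'_j$ is invariant under an open subgroup of $J$. It is also invariant under the open subgroup of $\mathrm{GL}_r(E_v)$ that fixes $\phi_v$. The product of these groups has open orbits on the tuples with nonsingular Gram matrix. ∎

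## 5. Proof of Theorem A

**Step 1: reduction to one choice of vectors.** Fix the data at the places above $\ell$ and $\infty$. Then $\Theta$ factors through an $H(\mathbb A_f^\ell)$-equivariant map from the irreducible representation
$$\sigma^\ell=\bigotimes_{v\nmid\ell\infty}\sigma_v$$
to the direct limit of the Chow groups. Once its image is known to be $\ell$-trivial, both sides of the formula are invariant sesquilinear forms on $\sigma^\ell$. The space of such forms is one-dimensional. So it suffices to prove the formula for one choice of vectors with $\prod_v\mathfrak Z_v^\natural\ne0$.

Let $S$ be the set of all places above a finite set of rational primes not containing $\ell$. Choose it to contain the dyadic places, the places where $E/\mathbb Q$ or $\pi$ is ramified, and at least one split place.

For $v\in S$, take $\phi_{iv}$ from Proposition 3.2, and take $\varphi_{iv}$ with $\mathfrak Z^\natural_v\ne0$. Outside $S$ take unramified data, so that $X_L$ has good reduction there.

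Let $\mathcal Z_i$ be the space of cycles spanned by the $Z_T(g,\phi_i)$ with $g\in G(\mathbb A^S)$. Only totally positive definite $T$ occur, because $\phi_{iv}$ is supported on independent tuples for $v\in S$. The cycles in $\mathcal Z_1$ are disjoint from those in $\mathcal Z_2$.

By weak approximation, $G(F)G(\mathbb A^S)$ is dense in $G(\mathbb A)$. So $\Theta_i=\Theta(\varphi_i,\phi_i)$ lies in the image of $\mathcal Z_i$.

Call a function on $G(\mathbb A^S)$ *negligible* if it extends to a continuous function of moderate growth on $G(F)\backslash G(\mathbb A)$ that is orthogonal to $\pi$. If $u$ lies above $v\in S$ and $\phi_{iv}$ is cuspidal at $\bar u$, then for $\gamma$ as in Theorem 4.1,
$$g\longmapsto\sum_T\int_{Z_T(g,\phi_i)}\gamma\quad\text{is negligible.}\tag{5.1}$$
Indeed, this function is zero or a finite sum of theta functions of the coherent space $V'$.

**Step 2: triviality of cycle classes.** Poincaré duality over $\breve E_u$ pairs $H^{2r}(X_{L,\breve E_u},\mathbb Q_\ell(r))$ perfectly with $H^{2r-1}(X_{L,\breve E_u},\mathbb Q_\ell(r))$. Apply Theorem 4.1(1) with $U=X_L$, at the two places above a split place in $S$. We find that all cycles in $\mathcal Z_1$ and $\mathcal Z_2$ are homologically trivial. By good reduction, their classes over $\breve E_u$ vanish for $u\nmid\ell$ outside $S$.

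For $u$ above $v\in S$, some $\phi_{iv}$ is cuspidal at $\bar u$. Then (5.1) and duality show that the class of $\Theta_i$ over $\breve E_u$ vanishes.

Thus for every finite $u\nmid\ell$, the class map on $\sigma^\ell$ has nonzero kernel. By irreducibility it is zero. This proves the first assertion of the theorem.

**Step 3: the Eisenstein series.** Put $\Phi=\phi_1\otimes\bar\phi_2$, with Gaussians at infinity. For $v\in S$, transversality implies that the Siegel–Weil section $f_{\Phi_v}$ on $\mathrm U(2r,2r)$ is supported on the big cell. The function $b\mapsto f_{\Phi_v}(\mathsf w\,\mathsf n(b))$ is a Schwartz function. Its Fourier transform is supported on nonsingular matrices represented by $V_v$.

Extend $f_{\Phi_v}$ to the holomorphic section supported on the big cell for which this function is independent of $s$. Use standard sections outside $S$, and let $\tilde E(s,g_1,g_2)$ be the resulting Eisenstein series, restricted to $G\times G$.

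For $g_i\in G(\mathbb A^S)$, the Whittaker factors at $S$ do not depend on $s$. They vanish unless the index is nonsingular and represented by $V_v$ for all $v\in S$. As in [LL1, Proposition 3.10], it follows that
$$\tilde E'(0,g_1,g_2)=\sum_{u\notin S\text{ nonsplit}}\mathfrak E_u(g_1,g_2).\tag{5.2}$$
Here $\mathfrak E_u$ collects the Fourier coefficients whose index fails to be represented by $V$ exactly at $u$. Archimedean places are included. The sum has no terms at $S$.

Put $\mathcal E(g_2)=\int\overline{\varphi_1(g_1)}\,\tilde E'(0,g_1,g_2)\,dg_1$. By the doubling identity, $\bar{\mathcal E}$ is a lowest weight form in $\pi$. The normalized local zeta integrals are holomorphic at $s=0$, and $L(\frac12,\pi)=0$. So, as in [LL1, Proposition 3.7],
$$\int\varphi_2(g)\mathcal E(g)\,dg=\frac{L'(\frac12,\pi)}{b_{2r}(0)}\prod_v\mathfrak Z_v^\natural.\tag{5.3}$$

**Step 4: places outside $S$.** Fix a totally positive definite $T_2$ and $g_2\in G(\mathbb A^S)$. A subscript $T_2$ will denote the $\psi_{T_2}^{-1}$-Fourier coefficient in $g_2$. For $u\notin S$,
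$$\mathrm{vol}^\natural(L)\sum_{T_1}\langle Z_{T_1}(g_1,\phi_1),Z_{T_2}(g_2,\phi_2)\rangle_u=\begin{cases}0&u\text{ split},\\ \mathfrak E_u(g_1,g_2)_{T_2}&u\text{ inert},\\ \mathfrak E_u(g_1,g_2)_{T_2}+\text{negligible}&u\mid\infty,\end{cases}\tag{5.4}$$
as functions of $g_1\in G(\mathbb A^S)$.

The finite cases are [LL1, Lemma 7.2 and Proposition 8.1] with $\mathtt R=\mathtt R'=S$. The inert case rests on the Kudla–Rapoport formula of Li–Zhang [LZ].

Those statements include Hecke operators, whose only role is to make the classes of the cycles and of their integral extensions vanish. For our cycles this holds already. They are homologically trivial, and $H^{2r}(\mathcal X,\mathbb Q_\ell(r))$ of a smooth proper model $\mathcal X$ injects into geometric cohomology, by base change and the Weil conjectures. Above $\ell$ one uses another coefficient prime.

For $u\mid\infty$, let $\mathsf g_{T_1}(g_1)$ and $\mathsf g_2$ be the Kudla Green currents of the two cycles. Let $\omega_{T_1}(g_1)$ be the tail form of the first. We allow indefinite $T_1$, for which the cycle is zero. By [Liu1, Theorem 4.20], as normalized in [LL1, §10],
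$$\mathfrak E_u(g_1,g_2)_{T_2}=\mathrm{vol}^\natural(L)\sum_{T_1}\int\mathsf g_{T_1}(g_1)*\bar{\mathsf g}_2 .$$
Let $\mathsf g_2^\heartsuit$ be a Green current for the second cycle with zero tail form. By Stokes' theorem, each star product exceeds the local height by
$$\int\omega_{T_1}(g_1)\wedge\overline{(\mathsf g_2-\mathsf g_2^\heartsuit)}.$$
The sum $\sum_{T_1}\omega_{T_1}(g_1)$ converges in the $C^\infty$ topology. It is the Kudla–Millson theta function of the coherent space of signature $(n-1,1)$ at $u$. So the difference is negligible, which proves (5.4).

**Step 5: conclusion.** Consider the finite-dimensional space of holomorphic forms spanned by $\bar{\mathcal E}$ and the components of $Z(\cdot,\phi_2)$. Its dual is spanned by the Fourier coefficients $f\mapsto f_T(g)$, with $T$ totally positive definite and $g\in G(\mathbb A^S)$. Choose finitely many $(c_j,T_j,g_j)$ such that
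$$\sum_jc_jf_{T_j}(g_j)=\int\bar\varphi_2f$$
on this space. Then the cycle $C=\sum_jc_jZ_{T_j}(g_j,\phi_2)$ represents $\Theta_2$.

Let $S_1$ be the set of places $u$ above $S$ such that $\phi_1$ is cuspidal at $\bar u$. For $u\in S_1$, choose $\gamma_u$ for $C$ as in (2.2). Define a linear form on $\mathcal Z_1$ by
$$h(Z)=\sum_{u\notin S}\langle Z,C\rangle_u+\sum_{u\in S_1}\log q_u\int_Z\gamma_u .$$

Suppose that $Z\in\mathcal Z_1$ is $\ell$-trivial. Each remaining place $u$ above $S$ is split, and $\bar\phi_2$ is cuspidal at $\bar u$. By Theorem 4.1(1) and the symmetry of local heights, $\langle Z,C\rangle_u=0$ there. Hence
$$h(Z)=\langle Z,\Theta_2\rangle .$$
In particular, $h$ kills the rationally trivial cycles in $\mathcal Z_1$. It therefore factors through the image of $\mathcal Z_1$ in the Chow group, and $h(\Theta_1)=\langle\Theta_1,\Theta_2\rangle$. By modularity, $h(Z(g,\phi_1))$ is an automorphic form.

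By (5.1), (5.2) and (5.4), for $g\in G(\mathbb A^S)$,
$$\mathrm{vol}^\natural(L)\,h(Z(g,\phi_1))=\sum_j\bar c_j\,\tilde E'(0,g,g_j)_{T_j}+\text{negligible}.$$
All terms extend continuously to $G(F)\backslash G(\mathbb A)$, and the identity extends by density. Integrating against $\bar\varphi_1$ gives
$$\mathrm{vol}^\natural(L)\,\langle\Theta_1,\Theta_2\rangle=\overline{\sum_jc_j(\bar{\mathcal E})_{T_j}(g_j)}=\int\varphi_2\,\mathcal E .$$
Theorem A now follows from (5.3). ∎

## 6. Proof of Corollary B

By [Dis, §3.2], $\Pi$ is the base change of a cuspidal $\pi$ that satisfies (a) and is generic at all finite places. This uses Mok's endoscopic classification, whose remaining inputs are supplied by [AGIKMS, HD]. The representation $\pi$ is tempered by [Car].

Since the order of vanishing is odd, the root number is $-1$ and $V$ is incoherent [Dis, §3.3]. The functions $L(s,\pi)$ and $L(s,\Pi)$ have the same order at $\frac12$. Indeed, they agree at almost all places, and tempered local factors are finite and nonzero at $\frac12$.

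By Theorem A, the map $\Theta$ is nonzero on the irreducible representation $\sigma=\bigotimes_{v\nmid\infty}\sigma_v$. It is therefore injective. Its image contains a nonzero homologically trivial class, and so consists of such classes.

Depending on conventions, the base change of $\sigma$ is $\Pi_f$ or its dual [Dis, §3.3]. In the second case, apply the argument to $\Pi^\vee\cong\Pi^c$, which has the same $L$-function. ∎
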